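\documentclass[12pt]{amsart}
\usepackage{amssymb}

\renewcommand{\L}{\mathbb{L}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathbf{G}_m}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\DM}{\operatorname{DM}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rk}{Remark}

\begin{document}
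\title[Smash-nilpotent cycles on abelian varieties]{Smash-nilpotent cycles on abelian varieties and the Lefschetz standard conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} Assuming the Lefschetz standard conjecture, we prove Voevodsky's smash-nilpotence conjecture for all abelian varieties in positive characteristic, and for all cycles of positive Beauville degree on abelian varieties in any characteristic.
\end{abstract}
\subjclass[2020]{14C15, 14C25, 14K05.}
\maketitle

\section*{Introduction}
We consider algebraic cycles with rational coefficients on smooth projective varieties over a field $k$. Such a cycle is called \emph{smash-nilpotent} when one of its external powers vanishes modulo rational equivalence. Algebraically trivial cycles have this property \cite{voe,voisin}, and Voevodsky's conjecture \cite[Conj. 4.2]{voe} asserts it for all numerically trivial cycles.

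On an abelian variety $A$, one has Beauville's decomposition \cite{B2}
\[CH^n_\Q(A)=\bigoplus_s CH^n_s(A),\]
where pull-back under multiplication by $m$ acts on $CH^n_s(A)$ by $m^{2n-s}$. The summands with $s\ne0$ are homologically trivial. Kahn and Sebastian proved that those with $s$ odd are smash-nilpotent, which settles the case of $3$-folds \cite{KS}; that case had also been obtained by O'Sullivan, see \cite{kahn}. Sebastian then treated $1$-cycles in any dimension \cite{seb}.

Voevodsky's conjecture for all varieties implies Grothendieck's standard conjecture of Lefschetz type. O'Sullivan showed that it follows from the latter together with the Bloch--Beilinson--Murre conjectures (\cite[11.5.3]{andrebook}, \cite[Th. 2]{kahn}). Our aim is to remove the Bloch--Beilinson--Murre conjectures in the case of abelian varieties, so that nothing at all is assumed about rational equivalence. Let $p\ge 0$ be the characteristic of $k$, and fix a prime $\ell\ne p$. Our hypothesis is:

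\begin{itemize}
\item[(B)] The Lefschetz standard conjecture holds in $\ell$-adic cohomology for smooth projective varieties over algebraically closed fields of characteristic $p$.
\end{itemize}

\begin{thm}\label{t0} Assume \textup{(B)}, and let $A$ be an abelian variety over $k$.
\begin{itemize}
\item[a)] Every element of $CH^n_s(A)$ with $s>0$ is smash-nilpotent.
\item[b)] If $p>0$, every numerically trivial cycle on $A$ is smash-nilpotent. The same holds on any smooth projective variety which is the image of a product of curves.
\end{itemize}
\end{thm}

There is no restriction on $k$, on $\dim A$ or on the codimension. Part b) uses the Tate conjecture for abelian varieties over finite fields, which follows from the recent preprint \cite{openai} by work of Milne \cite{milne99,milne26}. Part a) is independent of it.

Beauville conjectured that $CH^n_s(A)=0$ for $s<0$ and that $CH^n_0(A)$ injects into cohomology. Thus a) covers all the homologically trivial cycles which are expected to exist. For $p=0$, (B) follows from the Hodge conjecture, and numerically trivial cycles on $A$ are homologically trivial \cite{lieberman}. Hence:

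\begin{cor} Assume the Hodge conjecture. If an abelian variety in characteristic $0$ satisfies Beauville's conjecture, it satisfies Voevodsky's conjecture.
\end{cor}

These results fall short of Voevodsky's conjecture for abelian varieties in two ways. They are conditional on (B), which is open. Moreover, in characteristic $0$ we do not treat the summands with $s\le 0$, such as $CH^2_0$ of a $4$-fold.

As in \cite{KS}, nilpotence will come from Kimura's theorem on morphisms between even and odd motives. When $s$ is even, no odd motive is in sight, and we construct some in the triangulated category of mixed motives. In \S \ref{s2} we deduce from (B) that certain motives of cyclic covers are finite-dimensional. In \S \ref{s3} we degenerate them, and obtain a filtration of length $2d+1$ with finite-dimensional graded pieces on a motive containing that of any given $d$-fold. Parts a) and b) follow in \S \ref{s4} and \S \ref{s5}.

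Several ideas are borrowed. Combining (B) with a computation of cycles on the total space of a linear system is due to Voisin \cite{voisin13}, see also \cite{FLV}. Lemma \ref{lB} is a variant of Andr\'e's deformation principle \cite{andre}, and the partial trace in Proposition \ref{p1} is inspired by \cite{DR}. Ayoub used nearby cycles to transport finite dimensionality \cite{ayoubcons}. Our filtration is modelled on Beilinson's basic lemma and on his maximal extension functor \cite{beil}.

\section{Even and odd motives}\label{s1}

Extension of scalars is injective on rational Chow groups and preserves numerical triviality, so we assume $k$ algebraically closed. We also extend coefficients to $\bar\Q\subset \bar\Q_\ell$.

Let $\DM(S)$ be the triangulated category of motives with coefficients in $\bar\Q$ over a scheme $S$, with its six operations; constructible motives have an $\ell$-adic realisation compatible with these \cite{CD,ayoub}. If $q$ is the structural morphism of a variety $X$ over a field, we put $h(X,\sF)=q_*\sF$ and $h_c(X,\sF)=q_!\sF$, and omit $\sF$ when $\sF=\un$. For $Z\subset X$ closed, $\un_Z$ also denotes its direct image to $X$. Chow motives form a full tensor subcategory, with $\L=\un(-1)[-2]$. We call a morphism \emph{nilpotent} if one of its tensor powers is $0$. This property is stable under sums, and under composition and tensor product with arbitrary morphisms.

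A constructible motive $M$ over a field \emph{has parity $d$} if, for $n\gg0$, $M^{\otimes n}$ is killed by the idempotent
\begin{equation}\label{eq0}
\pi_n=\frac1{n!}\sum_{\sigma\in \mathfrak S_n}\sgn(\sigma)^{d+1}\sigma.
\end{equation}
Depending on $d$ modulo $2$, we also say that $M$ is even or odd. Parity can be tested after a field extension. It passes to duals and direct summands, is additive under tensor products, and is reversed by the shift. We shall use two further facts:

\begin{enumerate}
\item a morphism between motives of opposite parities is nilpotent (\cite[Prop. 6.1]{kimura}, whose proof is formal);
\item in a distinguished triangle $M'\to M\to M''$, if $M'$ and $M''$ have parity $d$, then so does $M$ \cite{gul,mazza}.
\end{enumerate}

A \emph{filtration of length $n$} on $M$ is a sequence $0=F^{n+1}\to F^n\to\dots\to F^1=M$. Its graded pieces $G_i$ are the cones of $F^{i+1}\to F^i$.

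\begin{lemma}\label{lghost} Suppose that each $G_i$ is even or odd. Let $V$ be odd, and let $\alpha:V\otimes M\to M$ extend to compatible morphisms $V\otimes F^i\to F^i$ and $\alpha_i:V\otimes G_i\to G_i$. Then the $n$-th iterate $\alpha^{(n)}:V^{\otimes n}\otimes M\to M$ is nilpotent.
\end{lemma}

\begin{proof} By duality, the $\alpha_i$ define a morphism $O\to\un$, where $O=\bigoplus_i V\otimes G_i\otimes G_i^\vee$ is odd. Let $e:\un\to C$ be its cone. Then $C$ is even by (2), and $\alpha_i\otimes e=0$ for all $i$. Hence $V\otimes F^i\to F^i\otimes C$ lifts to $F^{i+1}\otimes C$. By induction $\alpha^{(i)}\otimes e^{\otimes i}$ factors through $F^{i+1}\otimes C^{\otimes i}$, so that $\alpha^{(n)}\otimes e^{\otimes n}=0$.

It follows that $\alpha^{(n)}$ factors through $1_M\otimes v$, where $v:O_n\to \un$ is the fibre of $e^{\otimes n}$. Now $O_n$ is a successive extension of the motives $O\otimes C^{\otimes j}$, $0\le j<n$. It is odd by (2), so $v$ is nilpotent by (1).
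\end{proof}

\section{Kummer motives}\label{s2}

Let $N\ne p$ be a prime and $\chi:\mu_N(k)\to\bar\Q^\times$ a faithful character. To a $\mu_N$-torsor $\tilde U\to U$ we attach the invertible object $\sL\in \DM(U)$ which is the $\chi$-part of the direct image of $\un$. For the torsor $z^N=u$, with $u$ a unit, we denote it by $\sK(u)$. If $t$ is the coordinate of $\G$, then $h_c(\G,\sK(t^a))=0$ for $N\nmid a$.

Let $S$ be the spectrum of an extension of $k$, or a smooth curve over such a field. Let $q:U\to S$ be smooth and quasi-projective of pure relative dimension $d$. We say that $(U,\sL)$ is \emph{clean} if $U$ is open in a proper $S$-scheme $\bar U$ with the following property. Near each point of $\bar U-U$, the triple $(\bar U,U,\sL)$ is \'etale locally isomorphic over $S$ to a triple $(\bar U',U',\sL')$ near a fixed point of an action of $\G$ over $S$, which preserves $U'$ and pulls $\sL'$ back to $\sK(t^a)\boxtimes\sL'$ for some $a$ prime to $N$.

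For instance, this holds if $U$ is proper, or if the boundary is a relative normal crossing divisor along each component of which the torsor is ramified. Cleanness is preserved by base change, by fibre products over $S$, and by inverting $\sL$.

\begin{lemma}\label{lclean} If $(U,\sL)$ is clean, then $q_!\sL\to q_*\sL$ is an isomorphism. This motive is dualisable, with dual $q_!\sL^{-1}(d)[2d]$.
\end{lemma}

\begin{proof} Let $M\in\DM(S)$. In a local model, let $\sG$ be the direct image of $\sL'\otimes M_{U'}$ to $\bar U'$. By smooth base change, the action pulls $\sG$ back to $\sK(t^a)\boxtimes\sG$. At a fixed point $x$, we get $\un\boxtimes \sG_x\simeq\sK(t^a)\boxtimes\sG_x$ on $\G\times x$. Therefore $h_c(\G)\otimes \sG_x=0$, and $\sG_x=0$. So the two extensions of $\sL\otimes q^*M$ to $\bar U$ agree, and
\[q_!\sL\otimes M\simeq q_*(\sL\otimes q^*M)=\underline{\Hom}(q_!\sL^{-1}(d)[2d],M)\]
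for all $M$.
\end{proof}

Let $\sC(S)\subset \DM(S)$ consist of the direct summands of finite sums of motives $q_!\sL(n)[2n]$, with $(U,\sL)$ clean. It is a rigid tensor category, and
\begin{equation}\label{eq1}
\Hom(\un,q_!\sL(n)[2n])=CH^n(\tilde U)_\chi
\end{equation}
is the $\chi$-part of $CH^n(\tilde U)\otimes\bar\Q$. Suppose that $S$ is a curve with generic point $\eta$, and let $0\in S$. By \eqref{eq1}, for $M,M'\in \sC(S)$ any morphism $M_\eta\to M'_\eta$ extends to $S$, and the restriction of an extension to $0$ does not depend on its choice. This \emph{specialisation} is compatible with composition, tensor products and automorphisms of $(S,0)$.

From now on we assume (B). It is only used through the next lemma, in the following form \cite{kleiman}: for any ample class $\omega$, the operator which completes $\omega$ and the grading of cohomology to an $\mathfrak{sl}_2$-triple is algebraic.

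\begin{lemma}\label{lB} Let $E$ be the function field of a smooth projective curve $S$ over an algebraically closed field $K\supseteq k$. Let $(U,\sL)$ be clean over $E$, and let $W$ be a direct summand of $h_c(U,\sL)$ whose realisation has dimension $1$ and trivial Galois action. Then $W$ has an endomorphism of nonzero trace which factors through $Q_E$, for some Chow motive $Q$ over $K$.
\end{lemma}

\begin{proof} Choose a projective model of $\tilde U$ over $S$ and an alteration $Y$ of it which is smooth and projective over $K$ \cite{dJ}. Let $Y_\eta$ be the generic fibre of $\phi:Y\to S$. Using pull-back and push-forward along the alteration, we see that $h_c(\tilde U)\to h(\tilde U)$ factors through $h(Y_\eta)$. By Lemma \ref{lclean}, $W$ is a direct summand of $h(Y_\eta)$. Its realisation lies in the space $I\subseteq H^*(Y_{\bar\eta})$ of Galois invariants.

The regular divisor $Y_\eta\subset Y_E$ gives restriction and Gysin morphisms
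\[h(Y)_E\xrightarrow{\ \rho\ } h(Y_\eta)\xrightarrow{\ \rho'\ } h(Y)_E(1)[2],\]
and $\rho'\rho$ acts on cohomology as the class $F$ of a fibre. Let $\omega$ be ample on $Y$, and let $\Lambda_t$ be the operator attached as above to $\omega+tF$. It is a rational function of $t$, and is algebraic for integers $t\ge0$. It suffices to prove that, in Laurent series in $t^{-1/2}$,
\begin{equation}\label{eq2}
\rho\Lambda_t\rho'|_I=t^{-1}\bigl(1+O(t^{-1/2})\bigr).
\end{equation}
Indeed, for a large integer $t$, a cycle inducing $\Lambda_t$ will then yield the required endomorphism of $W$, with $Q=h(Y)$.

By the decomposition theorem \cite{BBD}, $R\phi_*\bar\Q_\ell[\dim Y]\simeq\bigoplus_i P_i[-i]$ with $P_i$ semisimple perverse sheaves. Thus $H^*(Y)=H_{-1}\oplus H_0\oplus H_1$, where $H_a=\bigoplus_i H^a(S,P_i)$. Only constant summands contribute to $H_{\pm1}$. Both $F$ and $\rho$ vanish on $H_0\oplus H_1$, and they induce isomorphisms $H_{-1}\simeq H_1$ and $H_{-1}\simeq I$ respectively. In particular $\rho'$ is injective on $I$.

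Write $\omega=\omega_0+\omega_1+\omega_2$, where $\omega_j$ raises $a$ by $j$ and $i$ by $2-j$. By the relative hard Lefschetz theorem \cite{BBD}, $\omega_0$ belongs to an $\mathfrak{sl}_2$-triple for the grading by $i$. Likewise $F$ belongs to one for the grading by $a$, and the two triples commute. Let $\Lambda'$ and $\Lambda''$ be their lowering operators. Let $\delta$ act on $H_a$ by $t^{-a/2}$. Then $\delta(\omega+tF)\delta^{-1}=\omega_0+F+O(t^{-1/2})$, whence
\[\delta\Lambda_t\delta^{-1}=\Lambda'+\Lambda''+O(t^{-1/2}).\]
Since $F\Lambda'F=0$ and $F\Lambda''F=F$, we get $F\Lambda_tF=t^{-1}(F+O(t^{-1/2}))$. As $F=\rho'\rho$, this gives \eqref{eq2}.
\end{proof}

\begin{prop}\label{p1} Let $X$ be a smooth projective $k$-variety of pure dimension $d$. Let $g_0,g_1$ be sections of a very ample line bundle $L$, whose divisors $H_0,H_1$ are smooth and transversal, and put $U=X-(H_0\cup H_1)$. For all large primes $N$, the motive
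\[P=h_c(U,\sK(g_1/g_0))\]
has parity $d$.
\end{prop}

\begin{proof} We may assume $X$ connected and $d>0$. Write $e(-)$ for the Euler characteristic. By Lemma \ref{lclean} and Artin vanishing, the realisation of $P$ is concentrated in degree $d$. As ramification is tame, its dimension is $b=(-1)^de(U)$. Put $m=b+1$; we shall show that $\pi_m$ kills $P^{\otimes m}$.

Let $D\ge 2m$ be invertible in $k$. Let $E$ be the function field of the affine space $V=H^0(X,L^D)$, and $f$ the generic section. Put
\[U_f=U_E-\{f=0\},\qquad u=g_1f/g_0^{D+1},\qquad r=(-1)^de(U_f).\]
The number $r$ is a polynomial in $D$ with leading term $D^d\deg X$. Fix $D$ such that $r\ge m$, and take $N>\max(r,D+1)$. Then $(U_f,\sK(u))$ is clean, and the realisation of
\[T=h_c(U_f,\sK(u))\in\sC(E)\]
has dimension $r$ and is concentrated in degree $d$.

\smallskip
\emph{Step 1: $\End(T^{\otimes m})=\bar\Q[\mathfrak S_m]$.} The permutations are linearly independent in the realisation, since $r\ge m$. So we need only bound the dimension by $m!$. By \eqref{eq1}, $\End(T^{\otimes m})$ is a quotient of $CH^{dm}(\tilde\Omega)_\chi$, where
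\[\Omega=\{(x_1,\dots,x_m,y_1,\dots,y_m,f)\in U^{2m}\times V\mid f(x_i)\ne 0,\ f(y_i)\ne0\}\]
and $\tilde\Omega$ is the torsor $z^N=\prod u(x_i)/u(y_i)$.

Stratify $U^{2m}$ according to which points coincide, and consider a stratum with $c$ distinct points. It has codimension $d(2m-c)$. Since $D\ge 2m$, these points impose independent conditions on $V$. Hence the part of $\Omega$ above the stratum is an affine bundle over the product of the stratum with $\G^c$, the coordinates $t_1,\dots,t_c$ being the values of $u$. The torsor becomes $z^N=\prod t_j^{n_j}$, where $n_j$ is the number of $x$'s minus the number of $y$'s equal to the $j$-th point. Note that $|n_j|\le m<N$.

If some $n_j\ne0$, the deck transformations are part of the $\G$-action $(z,t_j)\mapsto(\tau^{n_j}z,\tau^Nt_j)$. They act trivially on Chow groups, so the $\chi$-parts vanish. If all $n_j$ are $0$, then $c\le m$, and the stratum contributes in codimension $dm$ only if $c=m$. This leaves the $m!$ strata $y_i=x_{\sigma(i)}$, each contributing at most one dimension. We conclude by the localisation sequence.

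\smallskip
\emph{Step 2: a degeneration of $T$.} Write $f=g_0^D+\lambda f_1$, where $f_1$ is the generic point of an affine hyperplane of $V$ not containing $0$. Then $E=K_0(\lambda)$, where $K_0$ is the function field of this hyperplane. Let $K$ be an algebraic closure of $K_0$, and put $\lambda=\mu^D$ and $\mu=\nu^N$.

Blow up $H_0\times\{\mu=0\}$ in $X_K\times\A^1_\mu$, and let $\bar\sU$ be the pull-back of the result to $\A^1_\nu$. Its fibre at $0$ is the union of $X_K$ and of the projective completion of the line bundle $L|_{H_0}$, glued along $H_0$. Near $X_K$ we have $\mu=g_0y$, and off $X_K$ we have $g_0=\mu w$. In these two charts, respectively,
\begin{equation}\label{eq3}
u=\frac{g_1}{g_0}(1+y^Df_1),\qquad u=\nu^{-N}\,\frac{g_1(w^D+f_1)}{w^{D+1}}.
\end{equation}
Let $\sU\subset\bar\sU$ be the complement of the double locus of the special fibre and of the closures of the divisors of $g_0,g_1,f$ on the generic fibre. By \eqref{eq3} the torsor $z^N=u$ extends to $\sU$, with coordinate $z'=\nu z$ in the second chart.

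This extension is clean over a neighbourhood $S$ of $0$. Indeed, off the double locus the boundary has relative normal crossings, since $f_1$ is generic and $D$ is invertible; the exponents along its components are $1$, $1$ and $-(D+1)$. Along the double locus, a local model is $\{xy=\nu^N\}\times\A^{d-1}$, where $x=g_0$ and $g_1$ is either $1$ or a coordinate of $\A^{d-1}$. There the torsor is given by $z^N=g_1/x$ and $z'^N=g_1y$, and we use the action $(x,y)\mapsto(tx,t^{-1}y)$.

We obtain $\sT\in\sC(S)$ with generic fibre $T_{K(\nu)}$. The special fibre of $\sU$ is the disjoint union of $U_K$ and of an open subset of $L|_{H_0}$, so
\[\sT_0=P_K\oplus P',\]
where the realisation of $P'$ has dimension $r-b$. Take $S$ stable under $G=\operatorname{Gal}(K(\nu)/K(\mu))\simeq\mu_N$. This group acts on the whole situation, fixing $z$. It acts trivially on $P_K$. Since $z'=\nu z$, it acts on $P'$ through a faithful character $\psi$. Consequently:
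\begin{equation}\label{eq4}
\text{$G$ acts by $\psi^{r-i}$ on the summands of $\sT_0^{\otimes r}$ with exactly $i$ factors $P_K$.}
\end{equation}
These characters are distinct for $0\le i\le r$, because $N>r$.

\smallskip
\emph{Step 3: the determinant.} The realisation of $W=\pi_rT^{\otimes r}$ has dimension $1$. The absolute Galois group of $K(\mu)$ acts on it by a character of finite order: by the local monodromy theorem, a power of this character is unramified on $\P^1_K$. Let $\theta$ be the corresponding Artin motive of rank $1$. Like $W$, it extends over $S$. The group $G$ acts on $\theta_0$ as on the determinant of the realisation of $\sT_0$, that is, by $\psi^{r-b}$.

Lemma \ref{lB}, applied to $W\otimes\theta^{-1}$, gives an endomorphism of $W_{K(\mu)}$ with nonzero trace which factors through $Q\otimes\theta$, with $Q$ a Chow motive over $K$. Its finitely many conjugates over $E$ have the same trace. They factor in the same way, as $\theta$ is isomorphic to its conjugates. Their sum $\epsilon$ descends to $E$; purely inseparable extensions do not change $\DM$. We view $\epsilon$ as an endomorphism of $T^{\otimes r}$ with $\epsilon=\pi_r\epsilon\pi_r$.

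The specialisation $\epsilon_0$ factors $G$-equivariantly through a motive on which $G$ acts by $\psi^{r-b}$. By \eqref{eq4}, and since $m>b$,
\begin{equation}\label{eq5}
\epsilon_0\text{ vanishes on }P_K^{\otimes m}\otimes\sT_0^{\otimes(r-m)}.
\end{equation}

Let $\epsilon'\in\End(T^{\otimes m})$ be the partial trace of $\epsilon$ over the last $r-m$ factors. It satisfies $\pi_m\epsilon'=\epsilon'$ and has the same trace as $\epsilon$. By Step 1, it is a nonzero multiple of $\pi_m$. Its specialisation is the partial trace of $\epsilon_0$, which vanishes on $P_K^{\otimes m}$ by \eqref{eq5}. Hence $\pi_m$ kills $P^{\otimes m}$.
\end{proof}

\section{Passing to the limit}\label{s3}

We now let $H_1$ tend to $H_0$, so that the Kummer twist disappears. Let $\Psi$ be Ayoub's total nearby cycle functor over the henselisation of $k[t]$ at $t=0$ \cite[\S 10]{ayoub}. It preserves constructibility, and commutes with smooth pull-backs and projective push-forwards. It sends $\un$ to $\un$ on smooth schemes, and is a tensor functor on motives over the generic point \cite[Th. 10.19]{ayoub}.

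Let $x$ be the coordinate of $\P^1$, and let $i,j$ be the inclusions of $0$ and of its complement. Let $\sK_t$ be the extension by zero of $\sK(1-t/x)$ from $\P^1-\{0,t\}$, and put
\[\Xi=\Psi(\sK_t)\in\DM(\P^1_k).\]
Near the points of the special fibre other than $0$, the torsor extends, and it is trivial on that fibre. So $j^*\Xi=\un$. Moreover $h(\P^1,\sK_t)=0$, hence $h(\P^1,\Xi)=0$ and $i^*\Xi\simeq h_c(\A^1)[1]$. We thus have two distinguished triangles
\begin{equation}\label{eq6}
i_*\un(-1)[-2]\to j_!\un\to\Xi,\qquad j_!\un\to\un\to i_*\un.
\end{equation}

Let $X,g_0,g_1$ be as in Proposition \ref{p1}. Put $H=H_0$ and $\Sigma=H_0\cap H_1$. The blow-up of $\Sigma$ is $\tilde X=\{g_0=xg_1\}\subset X\times\P^1$. Call its projections $\beta$ and $\gamma$, and put
\[R=\beta_*\un=\un\oplus\un_\Sigma(-1)[-2],\qquad \Xi_X=\beta_*\gamma^*\Xi.\]
The restriction of $\Xi_X$ to $X-H$ is $\un$. By \eqref{eq6}, $R$ has a three-step filtration with
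\begin{equation}\label{eq7}
\operatorname{gr}^0R=\un_H,\qquad \operatorname{gr}^1R=\Xi_X,\qquad \operatorname{gr}^2R=\un_H(-1)[-2].
\end{equation}
If $Z\subset X$ is smooth and transversal to $H_0$, $H_1$ and $\Sigma$, then $\Xi_X|_Z=\Xi_Z$ by proper base change.

\begin{lemma}\label{lXi} For $N$ large, $h(X,\Xi_X)$ has parity $\dim X$.
\end{lemma}

\begin{proof} The morphism $\gamma^*\Xi\to\Psi(\gamma^*\sK_t)$ is an isomorphism. Near $x=0$ this holds because $\gamma$ is smooth there. Elsewhere it holds because $\tilde X$ is smooth and the torsor extends. Therefore $h(X,\Xi_X)=\Psi(h(\tilde X,\gamma^*\sK_t))$. The exceptional divisor contributes $h(\Sigma)\otimes h(\P^1,\sK_t)=0$, so $h(\tilde X,\gamma^*\sK_t)$ is the motive $P$ attached to the pair $(g_0,g_0-tg_1)$. We conclude by Proposition \ref{p1} over $\overline{k(t)}$, since $\Psi$ is a tensor functor.
\end{proof}

\begin{prop}\label{p2} Let $X$ be smooth projective of pure dimension $d$. There is an object $\sF\in\DM(X)$, containing $\un$ as a direct summand, with a filtration of length $2d+1$ such that $h(X,\sG)$ is even or odd for each graded piece $\sG$.
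\end{prop}

\begin{proof} Choose $d+1$ general pairs of hyperplane sections, indexed by $0\le a\le d$. Let $H^a,\Sigma^a,R^a,\Xi^a$ be the corresponding objects. We take $N$ large enough for the finitely many applications of Lemma \ref{lXi} below. Give $\sF=\bigotimes_aR^a$ the tensor product of the filtrations \eqref{eq7}, formed in the stable $\infty$-category underlying $\DM(X)$. Its $n$-th graded piece is the direct sum of the objects
\[\sG=\bigotimes_a\operatorname{gr}^{n_a}R^a,\qquad n_a\in\{0,1,2\},\quad\sum_a n_a=n.\]
As $\bigcap_aH^a=\emptyset$, we have $\sG=0$ unless some $n_a$ equals $1$. So only the values $1\le n\le 2d+1$ occur.

By \eqref{eq7}, each of $\Xi^a$, $\operatorname{gr}^0R^a[1]$ and $\operatorname{gr}^2R^a[1]$ is a successive extension of Tate twists of objects $\un_Z[l]$, with $Z\in\{X,H^a,\Sigma^a\}$ and $l\equiv\operatorname{codim}Z\pmod2$. Suppose for example that $n_0=1$, and let $c$ be the number of $a$ such that $n_a\ne1$. Then $\sG[c]$ is a successive extension of Tate twists of objects $\Xi^0\otimes\un_Z[l]$. Here $Z$ is an intersection of some of the $H^a$ and $\Sigma^a$ with $a>0$, and again $l\equiv\operatorname{codim}Z$.

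By Lemma \ref{lXi}, $h(Z,\Xi_Z)[l]$ has parity $d$. By (2) of \S \ref{s1}, $h(X,\sG)$ has parity $d+c\equiv n+1$, which depends only on $n$.
\end{proof}

\begin{prop}\label{p3} Let $X$ be smooth projective of pure dimension $d$, and let $U\subset X$ be an open subset which avoids an effective ample divisor $\Theta$. Let $\iota:h_c(U)\to h(U)$ be the canonical morphism. Then $\iota^{\otimes n}\circ\pi_n=0$ for $n\gg0$, with $\pi_n$ as in \eqref{eq0}.
\end{prop}

\begin{proof} The assertion means that $\sum_\sigma\sgn(\sigma)^{d+1}\Gamma_\sigma$ vanishes in $CH^{dn}_\Q(U^{2n})$, where $\Gamma_\sigma$ is the graph of $\sigma$. So we may assume $U=X-\Theta$, with $\Theta$ very ample. If $\Theta$ is smooth, take $H=\Theta$: then $\iota$ factors through $h(X,\Xi_X)$, and Lemma \ref{lXi} applies. In general, put $\Theta$ in a pencil with smooth generic member. Apply the previous case to the geometric generic member, and specialise the resulting rational equivalence.
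\end{proof}

\section{Cycles of positive degree}\label{s4}

\begin{prop}\label{p4} Let $X$ be smooth projective of pure dimension $d$, and let $V\to h(X)$ be a morphism with $V$ odd. The cup product $V^{\otimes m}\to h(X)$ is nilpotent for $m>2d$.
\end{prop}

\begin{proof} By adjunction we have a morphism $V_X\to\un$ in $\DM(X)$. It induces morphisms $V\otimes h(X,\sG)\to h(X,\sG)$, natural in $\sG$. By Proposition \ref{p2} and Lemma \ref{lghost}, their $m$-th iterate is nilpotent for $\sG=\sF$, hence for $\sG=\un$. Now compose with the unit $\un\to h(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t0} a)] Let $g=\dim A$, and let $h(A)=\bigoplus h^m(A)$ be the canonical decomposition \cite{denmur}. The motive $h^1(A)$ is odd, and cup product identifies $h^m(A)$ with a direct summand of $h^1(A)^{\otimes m}$ \cite{kunn}. Put $d=g-n$. By Poincar\'e duality,
\[CH^n_s(A)=\Hom(\L^n,h^{2n-s}(A))=\Hom(h^{2d+s}(A),\L^d).\]
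By \cite{dJ}, this group is spanned by the composites
\[h^{2d+s}(A)\to h(A)\xrightarrow{\phi^*} h(X)\to\L^d,\]
where $\phi:X\to A$ runs through morphisms from smooth projective $d$-folds. For $s>0$ they are nilpotent by Proposition \ref{p4}, applied to $V=h^1(A)$.
\end{proof}

\begin{rk} The bound $2d$ in Proposition \ref{p4} is sharp, as one sees by taking for $X$ an abelian variety. The sharp bound is what is needed to reach every $s>0$.
\end{rk}

\section{The case of positive characteristic}\label{s5}

Let $S$ be a smooth connected affine curve over $k$. Let $C\to S$ be a smooth projective family of connected curves of genus $\ge2$, with a section whose normal bundle is trivial. The section defines a direct summand $h^1(C/S)$ of the relative motive of $C$. Put
\[\sV=h^1(C/S)^{\otimes n}(c)[2c].\]
The following holds in any characteristic.

\begin{prop}\label{p5} Let $Z:\un\to\sV$ be a morphism in $\DM(S)$, and let $s_0,s_1\in S(k)$. If $Z_{s_0}=0$, then $Z_{s_1}$ is nilpotent.
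\end{prop}

\begin{proof} We may assume $s_0\ne s_1$. We first extend $Z_{s_1}^{\otimes2}$ to a compactly supported class on another curve.

Let $\bar S$ be the smooth completion of $S$. Choose $\phi:\bar S\to\P^1$ with no pole other than $s_0$, vanishing on $\bar S-S$, and such that $\phi(s_1)=1$. Let $\Gamma$ be the normalisation of a component through $(s_1,s_1)$ of the curve
\[\{(x,y)\in\bar S\times\bar S\mid\phi(x)=1/\phi(y)\}.\]
Let $p_1,p_2$ be its projections, and $\Gamma^\circ\subset\Gamma$ the inverse image of $(S-s_0)^2$. If one coordinate of a point of $\Gamma$ lies outside $S$, the other one is $s_0$. So every point of $\Gamma-\Gamma^\circ$ has a coordinate equal to $s_0$.

Extend $\sV|_{S-s_0}$ by zero to $S$, and let $\sV'$ be the direct image of the result to $\bar S$. As $Z_{s_0}=0$, $Z$ gives rise to a morphism $\un\to\sV'$. By the above, $p_1^*\sV'\otimes p_2^*\sV'$ is the extension by zero of its restriction $\sW$ to $\Gamma^\circ$. Hence $Z_{s_1}^{\otimes2}$ factors as
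\begin{equation}\label{eq8}
\un\to h_c(\Gamma^\circ,\sW)\to h(\Gamma^\circ,\sW)\to\sV_{s_1}^{\otimes2}.
\end{equation}
This remains true if we replace $\Gamma$ by a finite cover.

Let $C^\circ$ be the complement of the section in $C$. Let $q:U\to\Gamma^\circ$ be the fibre product of $n$ copies of $p_1^*C^\circ$ and $n$ copies of $p_2^*C^\circ$. The motive $h^1(C/S)$ is a direct summand of both direct images of $\un$ from $C^\circ$, with and without supports, compatibly with the morphism between them. By the K\"unneth formula, the identity of $\sW$ factors through a twist of $q_!\un\to q_*\un$. So \eqref{eq8} factors as
\begin{equation}\label{eq9}
\un\xrightarrow{\ v\ } h_c(U)(2c)[4c]\xrightarrow{\ \iota\ } h(U)(2c)[4c]\to\sV_{s_1}^{\otimes2}.
\end{equation}

Let us check that Proposition \ref{p3} applies to $U$. After a finite cover of $\Gamma$, the two families of curves have regular, projective, strictly semistable models over $\Gamma$. The intersection form on the components of a fibre has kernel spanned by the fibre. Hence each model carries a relatively ample divisor which is the sum of a positive multiple of the section and of a divisor lying over $\Gamma-\Gamma^\circ$. The $2n$-fold fibre product of the models is resolved by blow-ups with centres over $\Gamma-\Gamma^\circ$ \cite{hartl}. This gives a smooth projective $X\supset U$, with a relatively ample divisor supported on $X-U$ whose horizontal part is effective. Adding a large multiple of the fibres over $\Gamma-\Gamma^\circ$ makes this divisor effective and ample.

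Since $\dim U=2n+1$ is odd, $\pi_m$ is here the symmetriser. The source of $v$ is $\un$, so $v^{\otimes m}=\pi_m\circ v^{\otimes m}$. By Proposition \ref{p3}, the $m$-th tensor power of \eqref{eq9} vanishes for $m\gg0$.
\end{proof}

Now let $p>0$. The Hodge conjecture holds for complex abelian varieties of CM type \cite[Th. 1.1]{openai}. By theorems of Milne (see also \cite[\S 3]{milne26}), this has the following consequences:

\begin{itemize}
\item[(i)] numerical and $\ell$-adic homological equivalence agree on abelian varieties over $k$ \cite{milne02};
\item[(ii)] the full Tate conjecture holds for abelian varieties over finite fields \cite{milne99}. By \cite[Th. 1.10]{kahn03}, rational and numerical equivalence therefore agree on abelian varieties over $\bar\F_p$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t0} b)] The motives of the varieties in question are direct summands of sums of Tate twists of motives $h^1(C)^{\otimes n}$, for a pointed curve $C$ of genus $\ge2$. So it is enough to consider a numerically trivial morphism $Z:\un\to h^1(C)^{\otimes n}(c)[2c]$. It is a cycle on a power of the Jacobian of $C$, hence is homologically trivial by (i).

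The pointed curve and $Z$ come from a family over an integral affine $\bar\F_p$-variety $B$, by pull-back along a point $s_1\in B(k)$. We may assume $B$ smooth and the normal bundle of the section trivial. Choose $s_0\in B(\bar\F_p)$. The cycle $Z_{s_0}$ is homologically trivial, hence zero by (ii). Join $s_0$ and $s_1$, if they are distinct, by an irreducible curve in $B_k$, and apply Proposition \ref{p5} to its normalisation.
\end{proof}

\begin{rk} A smash-nilpotent cycle has class $0$ in every Weil cohomology. For $p>0$, the hypothesis (B), made for a single prime $\ell$, thus implies that numerical and homological equivalence agree on abelian varieties for every Weil cohomology.
\end{rk}

\end{document}
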